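\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\setminus}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{co}[theo]{Corollary}
\newtheorem{pr}[theo]{Proposition}
\newtheorem*{conj*}{Quasihomogeneity Conjecture}
\theoremstyle{remark}
\newtheorem{re}[theo]{\sc Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\title[Bifurcation locus and contractible fibers]{Bifurcation locus and contractible fibers of a polynomial $f:\C^n\to\C$}
\author{Claude}
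\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a contractible hypersurface of $\C^n$ with an isolated singular point which is not log canonical is weighted homogeneous in suitable polynomial coordinates. The same holds for a polynomial with such a singular point and only one bifurcation value. This extends the Lin--Zaidenberg theorem to all dimensions and proves Zaidenberg's Quasihomogeneity Conjecture for these singularities. It follows that the cone over a smooth hypersurface of degree greater than $n$ in $\PP^{n-1}$ has only one embedding into $\C^n$, up to automorphisms. We also show that the conjecture fails for a surface with a node.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C^n\to\C$, $n\ge2$, be a non-constant polynomial function. By the work of Thom and Verdier \cite{Th}, \cite{Ve}, there is a minimal finite set $B(f)\subset\C$, the \emph{bifurcation set}, over whose complement $f$ is a $C^\infty$ fiber bundle. This remains true if $\C^n$ is replaced by any smooth affine variety. Besides the critical values, $B(f)$ may contain values which come from the behaviour of $f$ at infinity.

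For $n=2$ a single fiber already restricts $B(f)$. Gwo\'zdziewicz \cite{Gw} bounded the number of nonzero bifurcation values at infinity by the number of branches at infinity of $f^{-1}(0)$, and Jelonek and Tib\u ar \cite{JT} refined this bound. In the extreme case of a contractible fiber, $f$ itself is known. An irreducible $f$ with contractible zero fiber is a coordinate if this fiber is smooth (Abhyankar--Moh \cite{AM}, Suzuki \cite{Su}), and it becomes $x^k-y^l$ after an automorphism if this fiber is singular (Lin--Zaidenberg \cite{LZ}). Bodin \cite{Bo} classified the reduced polynomials in two variables with $B(f)=\{0\}$.

Much less is known for $n\ge 3$. Kaliman \cite{Ka} proved that a polynomial on $\C^3$ with general fiber $\C^2$ is a coordinate. The Abhyankar--Sathaye problem asks whether one fiber isomorphic to $\C^{n-1}$ is enough. It is open for $n=3$, and counterexamples for $n\ge4$ have been announced \cite{OA}. For singular fibers, Zaidenberg proposed in 1995 the following extension of the Lin--Zaidenberg theorem \cite{Za2}, \cite{Za3}.

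\begin{conj*}
If a reduced irreducible hypersurface $\{f=0\}\subset\C^n$ is contractible and has an isolated singular point, then $f$ is quasihomogeneous up to a polynomial automorphism of $\C^n$.
\end{conj*}

We call a polynomial $g$ \emph{weighted homogeneous} with weights $w_1,\dots,w_n$ if the $w_i$ are positive rational numbers and $\sum w_iy_i\,\partial g/\partial y_i=g$. Let
\[
c_p(f)=\sup\{c>0 \mid |f|^{-2c} \text{ is integrable near } p\}
\]
be the \emph{log canonical threshold} of $f$ at $p$. If $f(p)=0$, then $c_p(f)$ is a rational number in $(0,1]$ and the supremum is not attained, see \cite{Ko}. The point $p$ is \emph{log canonical} if $c_p(f)=1$. We consider points $o\in f^{-1}(0)$ such that
\begin{equation}\label{star}
c_p(f)>c_o(f)\quad\text{for all } p\neq o \text{ close to } o .
\end{equation}
Every isolated critical point which is not log canonical satisfies \eqref{star}. This includes all isolated critical points of multiplicity greater than $n$, and all singular points of reduced plane curves except nodes. Many non-isolated singularities satisfy \eqref{star} too.

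We can now state the main result.

\begin{theo}\label{main}
Let $X=\C^n$, $n\ge2$, or more generally let $X$ be a smooth affine variety of dimension $n\ge 2$ with the integral homology of a point. Let $f$ be a non-constant regular function on $X$, and let $o\in f^{-1}(0)$ satisfy \eqref{star}. The following are equivalent:
\begin{enumerate}
\item The fiber $f^{-1}(0)$ has the rational homology of a point.
\item $B(f)=\{0\}$.
\item No value $b\ne0$ has vanishing homology: $H_*(f^{-1}(\Delta),f^{-1}(t);\Q)=0$ for a small disc $\Delta$ centered at $b$ and $t\in\Delta\m\{b\}$.
\item There is an isomorphism $\varphi:\C^n\to X$ with $\varphi(0)=o$ such that $f\circ\varphi$ is weighted homogeneous, with weights of sum $c_o(f)$.
\end{enumerate}
\end{theo}

\begin{co}\label{emb}
Let $g:\C^n\to\C$, $n\ge 2$, be weighted homogeneous, with an isolated critical point and with $\sum w_i<1$. Then every closed embedding $\{g=0\}\to\C^n$ extends to a polynomial automorphism of $\C^n$.
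\end{co}

This applies to the cone over any smooth hypersurface of degree greater than $n$ in $\PP^{n-1}$, and to $x_1^{a_1}+\dots+x_n^{a_n}=0$ when $\sum 1/a_i<1$. On the other hand, the conjecture is false without a restriction on the singular point.

\begin{pr}\label{ex}
There is a contractible irreducible surface in $\C^3$ whose only singular point is a node and which has no nontrivial $\C^*$-action.
\end{pr}

\begin{re}
In Theorem \ref{main} the singularity at $o$ is not assumed to be quasihomogeneous, and nothing is assumed about the other singularities of $f$, at finite distance or at infinity. For $n=2$ we get a new proof of the Lin--Zaidenberg theorem quoted above, and of Zaidenberg's theorem that an acyclic surface containing a singular irreducible contractible curve is $\C^2$ \cite{Za1}. For $n\ge3$ we know of no earlier general result on the conjecture. The closest predecessor of Corollary \ref{emb} known to us is Jelonek's theorem \cite{Je} that embeddings of the cross $x_1\cdots x_n=0$ into $\C^n$ extend to automorphisms.
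\end{re}

\begin{re}
The inequality in \eqref{star} has to be strict. The polynomial
\begin{equation}\label{tdp}
P(x,y,z)=\big((1+xz)^3-(1+yz)^2\big)/z
\end{equation}
of tom Dieck and Petrie \cite{tDP} has a contractible zero fiber, and its threshold equals $5/6$ along its critical locus. This locus is isomorphic to $\C^*$, so (d) fails. We do not know whether the conjecture holds for isolated singularities which are log canonical but not rational, such as cones of degree $n\ge 3$.
\end{re}

The proof constructs the Euler vector field of $f$, which recalls K.~Saito's local criterion \cite{Sa} and its version for affine plane curves \cite{AS}. We obtain this field from a holomorphic $(n-1)$-form on a cyclic cover, using Deligne's Hodge theory. The first step combines a mod $p$ argument from knot theory \cite{Mi} with Broughton's decomposition of the vanishing homology \cite{Br}. The proof that the field is complete is related to Aizenman's criterion for real measure preserving flows \cite{Ai}.

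\section{Proof of Theorem \ref{main}}

The $\C^*$-action shows that (d) implies (a) and (b), and (b) clearly implies (c). We have to prove (a)$\Rightarrow$(c)$\Rightarrow$(d). Put $E=f^{-1}(0)$ and $U=X\m E$. Cohomology has complex coefficients unless others are indicated.

\begin{lem}\label{acyc}
Condition {\rm(a)} implies {\rm(c)}.
\end{lem}

\begin{proof}
Homology groups of algebraic varieties are finitely generated, so $H^*(X,E;\F_p)=0$ for some prime $p$. Let $q$ be a power of $p$ and let $j:U\to X$ be the inclusion. The variety $X_q=\{s^q=f\}\subset X\times\C$ contains $E$ as $\{s=0\}$, and $H^*(X_q,E;\F_p)=H^*(X,j_!\mathcal R)$, where $\mathcal R$ is the local system on $U$ given by the regular representation of $\Z/q$ over $\F_p$. This representation is an iterated extension of trivial ones. Hence $H^*(X_q,E;\F_p)=0$, and therefore $H^*(X_q,E)=0$. Taking eigenspaces we get $H^*(X,j_!f^*L)=0$, where $L$ is a rank one local system on $\C^*$ whose monodromy $\zeta$ has order $q$.

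Let $\Delta_0^*$ be a small punctured disc around $0$. Only finitely many numbers occur as eigenvalues of the monodromy of $f$ over $\Delta_0^*$, or of the local Milnor monodromies at the points of $E$. Take $q$ so large that $\zeta^{\pm1}$ is not among them. The Wang sequences give $j_!f^*L=Rj_*f^*L$ and $H^*(f^{-1}(\Delta_0^*),f^*L)=0$. Consequently
\[
H^*(U,f^{-1}(\Delta^*_0);f^*L)=0 .
\]
Join $\Delta_0^*$ by disjoint arcs to small discs $\Delta_b$ around the points $b\in B(f)\m\{0\}$, and let $t_b$ be the end points. By homotopy and excision, the group above is $\bigoplus_bH^*(f^{-1}(\Delta_b),f^{-1}(t_b))$. This proves (c).
\end{proof}

From now on we assume (c). It says that the sheaves $R^if_*\C$ are locally constant on $\C^*$. Since $X$ is smooth, Verdier duality shows that the sheaves $R^if_!\C$ are locally constant on $\C^*$ as well.

Let $\bar X$ be a smooth projective compactification of $X$. We have $H^1(\bar X)=0$, so $\Pic\bar X$ embeds into $H^2(\bar X,\Z)$. The latter group is generated by boundary divisors, because $H^2(X,\Z)=0$. Thus $\Pic X=0$, and we may fix a regular $n$-form $\omega$ on $X$ without zeros.

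Write $c=c_o(f)=k/m$ with positive integers $k,m$, and put $d=n-1$. The variety
\[
Y^\circ=\{(x,s)\in X\times\C^*\mid s^m=f(x)\}
\]
is an \'etale Galois cover of $U$, possibly disconnected, whose group $G$ consists of the $m$-th roots of unity. Choose a $G$-equivariant smooth projective compactification $Y$ of $Y^\circ$ such that $D=Y\m Y^\circ$ is a simple normal crossing divisor and the two projections extend to morphisms $\pi:Y\to\bar X$ and $s:Y\to\PP^1$. Let $D_0$ and $D_\infty$ be the reduced fibers of $s$ over $0$ and $\infty$, and let $D'$ be the union of all other components of $D$. We put
\[
\Xi=s^{-k}\pi^*\omega,\qquad
\cH=\{\alpha\in H^0(Y,\Omega^d_Y)\mid \alpha|_Z=0\text{ for every component $Z$ of } D'\}.
\]
Here $\alpha|_Z$ is the pull-back of $\alpha$ to $Z$ as a differential form. The rational $n$-form $\Xi$ has neither zeros nor poles on $Y^\circ$.

We recall the facts about mixed Hodge structures which will be used, in addition to the strictness of morphisms.

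\begin{theo}[\cite{De}, \cite{PS}]\label{hodge}
Let $V$ be a complex algebraic variety.
\begin{enumerate}
\item The Hodge numbers $h^{p,q}$ of $H^i(V)$ and of $H^i_c(V)$ vanish unless $0\le p,q\le\min(i,\dim V)$. The weights of $H^i_c(V)$ are at most $i$.
\item If $V$ is a dense open subset of a smooth projective variety $\bar V$, then the weights of $H^i(V)$ are at least $i$, and $H^0(\bar V,\Omega^i)\to F^iW_iH^i(V)$ is bijective.
\item If $V$ is projective, there is a natural surjection $H^i(V,\cO_V)\to\Gr^0_FH^i(V)$. If moreover $V$ is a simple normal crossing divisor, then this map is bijective, and $\Gr^W_iH^i(V)$ embeds into the sum of the $H^i$ of the components of $V$.
\end{enumerate}
\end{theo}

In the sums below, $Z$ runs over irreducible components.

\begin{lem}\label{forms}\
\begin{enumerate}
\item For $a=0$ and for $a=\infty$, the restriction $\cH\to\bigoplus_{Z\subset D_a}H^0(Z,\Omega^d_Z)$ is bijective.
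\item The inclusion $\bigoplus_{Z\subset D_0}H^0(\Omega_Y^n(Z)/\Omega^n_Y)\subset H^0(\Omega^n_Y(D_0)/\Omega^n_Y)$ is an equality.
\end{enumerate}
\end{lem}

\begin{proof}
We treat $a=0$; the case $a=\infty$ is symmetric. Put $A=Y\m D_\infty$ and let $K$ be the direct image with proper supports of the constant sheaf under $s:A\m D'\to\C$. Over $\C^*$ it is the pull-back of $Rf_!\C$ by $s\mapsto s^m$, so its cohomology sheaves are locally constant there. Hence $H^*(\C,K)$ maps isomorphically onto the cohomology of the stalk $K_0$. In other words, restriction is an isomorphism of mixed Hodge structures
\begin{equation}\label{iso}
M:=H^d(A,A\cap D')\ \cong\ H^d(D_0,D_0\cap D')=H^d_c(D_0\m D').
\end{equation}

(a) We compute $F^dM$ on both sides. By Theorem \ref{hodge}(a), removing a closed subset of dimension less than $d$ from a variety does not change $F^dH^d_c$. So the right side of \eqref{iso} shows that restriction maps $F^dM$ isomorphically onto $\bigoplus_{Z\subset D_0}H^0(Z,\Omega^d_Z)$. It also shows that $M$ has weights at most $d$. On the left we have the exact sequence
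\[
H^{d-1}(A\cap D')\to M\to H^d(A)\to H^d(A\cap D'),
\]
whose first term has $F^d=0$. Therefore $F^dM$ consists of the forms $\alpha\in F^dW_dH^d(A)=H^0(Y,\Omega^d_Y)$ whose class vanishes on $A\cap D'$. Forms in $\cH$ have this property. Conversely, this property gives $\alpha|_Z=0$ for each component $Z$ of $D'$, by Theorem \ref{hodge}(b) applied to $A\cap Z$. Thus $F^dM=\cH$.

(b) Since $\dim (D_0\cap D')<d$, Theorem \ref{hodge}(c) gives $\Gr^0_FH^d(D_0\cap D')=0$. By \eqref{iso}, the map $\Gr^0_FM\to\Gr_F^0H^d(D_0)$ is then onto. It factors through $\Gr^0_FH^d(A)$, where only the Hodge type $(0,d)$ occurs, because $A$ is smooth. So only this type occurs in $\Gr^0_FH^d(D_0)$, and Theorem \ref{hodge}(c) yields
\[
\dim H^d(D_0,\cO_{D_0})\le\sum_{Z\subset D_0}\dim H^d(Z,\cO_Z).
\]
The sheaves $\Omega^n_Y(D_0)/\Omega^n_Y$ and $\Omega^n_Y(Z)/\Omega^n_Y$ are the dualizing sheaves of $D_0$ and $Z$, so Serre duality proves (b).
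\end{proof}

The hypothesis \eqref{star} is used only in the next lemma.

\begin{lem}\label{W}
There is a component $W$ of $D_0$ with $\pi(W)=\{o\}$ along which $\Xi$ has a simple pole, and such that $\Res_W\Xi$ is holomorphic on all of $W$.
\end{lem}

\begin{proof}
A meromorphic $n$-form is holomorphic exactly where it is locally square integrable. The map $\pi$ is proper and generically finite, and $|\Xi|^2=\pi^*(|f|^{-2c}|\omega|^2)$. By \eqref{star}, $\Xi$ has no poles over a punctured neighbourhood of $o$. Since $|f|^{-2c}$ is not integrable at $o$, some polar components of $\Xi$ meet $\pi^{-1}(o)$. Their union $T$ is then contained in $\pi^{-1}(o)\subset D_0$. The poles along $T$ are simple, because $|s|^{\varepsilon}|\Xi|^2$ is integrable near $T$ for every $\varepsilon>0$.

So the polar part of $\Xi$ along $T$ is a global section of $\Omega^n_Y(T)/\Omega^n_Y\subset\Omega^n_Y(D_0)/\Omega^n_Y$. By Lemma \ref{forms}(b), its residue on any component $W$ of $T$ is holomorphic.
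\end{proof}

For holomorphic $d$-forms $\alpha,\alpha'$ on $Y$ and a prime divisor $Z\subset Y$, put $(\alpha,\alpha')_Z=i^{d^2}\int_Z\alpha\wedge\overline{\alpha'}$, and extend this linearly in $Z$. Holomorphic forms on $Y$ are closed, so the result is zero for principal divisors. For a prime divisor $Z$ we have $(\alpha,\alpha)_Z\ge0$, with equality only if $\alpha|_Z=0$. By Lemma \ref{forms}(a),
\[
\langle\alpha,\alpha'\rangle:=(\alpha,\alpha')_{s^*(0)}=(\alpha,\alpha')_{s^*(\infty)}
\]
is a $G$-invariant Hermitian scalar product on $\cH$, and there are two orthogonal decompositions
\[
\cH=\bigoplus_{Z\subset D_0}\cH_Z=\bigoplus_{Z\subset D_\infty}\cH_Z .
\]
For $Z\subset D_a$, the space $\cH_Z\cong H^0(Z,\Omega^d_Z)$ consists of the forms whose pull-backs to the other components of $D_a$ vanish. A form $\alpha\in\cH$ is orthogonal to $\cH_Z$ if and only if $\alpha|_Z=0$.

\begin{lem}\label{sigma}
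There are a form $\sigma\in\cH$ and a nonzero regular function $h$ on $U$ such that:
\begin{enumerate}
\item $s^k\sigma$ is $G$-invariant and $\frac{df}{f}\wedge\sigma=h\,\Xi$.
\item $\sigma|_W\neq0$ and $\ord_Wh=0$.
\item $\sigma|_Z=0$ for every component $Z$ of $\{h=0\}\subset Y^\circ$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be a union of components of $D$. The cohomology $H^*(Y,T)$ is computed by the $C^\infty$ forms whose pull-backs to the components of $T$ vanish, and also by the subcomplex of forms vanishing near $T$. Given $\alpha\in\cH$, choose a closed form $\beta$ which vanishes near $D'$ and represents the class of $\bar\alpha$ in $H^d(Y,D')$. Then $\Xi\wedge\beta$ is a closed $C^\infty$ form on $Y\m(D_0\cup D_\infty)$. For a regular value $r>0$ of $|s|$ put
\[
\ell(\alpha)=\int_{|s|=r}\Xi\wedge\beta .
\]
By Stokes' theorem this depends neither on $r$ nor on $\beta$. The functional $\ell$ is antilinear, so there is a unique $\sigma\in\cH$ with $\ell(\alpha)=\langle\sigma,\alpha\rangle$ for all $\alpha$. For $\gamma\in G$ we have $\gamma^*\Xi=\gamma^{-k}\Xi$. Hence $\ell(\gamma^*\alpha)=\gamma^k\ell(\alpha)$ and $\gamma^*\sigma=\gamma^{-k}\sigma$. The equation in (a) therefore defines an invariant regular function on $Y^\circ$, that is, a regular function $h$ on $U$.

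Let $Z\subset D_a$, $a\in\{0,\infty\}$, and let $\alpha\in\cH_Z$. We may choose $\beta$ vanishing near $D'$ and near all components of $D_a$ other than $Z$. Apply Stokes' theorem on the side of $\{|s|=r\}$ which contains $D_a$. If $\Xi$ has no pole along $Z$, we get $\ell(\alpha)=0$. Thus, for the components $Z$ of $D_0\cup D_\infty$,
\begin{equation}\label{pole}
\sigma|_Z\ne0\ \Longrightarrow\ \ord_Z\Xi\le-1 .
\end{equation}
For $Z=W$, Lemma \ref{W} allows us to take $\alpha\in\cH_W$ with $\alpha|_W=\Res_W\Xi$. The residue formula gives
\[
\ell(\alpha)=\pm2\pi i\int_W\Res_W\Xi\wedge\beta=\pm2\pi i\int_W\alpha\wedge\bar\alpha\neq0 .
\]
So $\sigma|_W\ne0$.

If $Z\subset D_0\cup D_\infty$ and $\sigma|_Z\neq0$, then $\frac{df}f\wedge\sigma$ has a pole of order exactly one along $Z$, so $\ord_Zh=-1-\ord_Z\Xi$. For $Z=W$ this shows that $h\ne0$ and proves (b). In general it shows, by \eqref{pole}, that $\ord_Zh\ge0$. Now consider the principal divisor of $h$ on $Y$:
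\[
0=(\sigma,\sigma)_{\dv h}=\sum_Z\ord_Z(h)\,(\sigma,\sigma)_Z .
\]
The terms with $Z\subset D'$ vanish. We have just seen that those with $Z\subset D_0\cup D_\infty$ are non-negative. The remaining ones are non-negative since $h$ is regular on $Y^\circ$. So every term vanishes, which proves (c).
\end{proof}

Define a vector field $\theta$ on $Y^\circ$ by $\iota_\theta\Xi=\sigma$. It is $G$-invariant, so it descends to a regular vector field on $U$. Lemma \ref{sigma}(a) says that $\theta(f)=hf$. Put $\xi=\theta/h$ and $\Theta=h\,\Xi$. Then
\begin{equation}\label{xi}
\xi(f)=f,\qquad\iota_\xi\Theta=\sigma,\qquad L_\xi\Theta=d\sigma=0 .
\end{equation}
We denote by $\Phi_\tau$ the local flow of $\xi$, with complex time $\tau$.

\begin{lem}\label{lin}
The field $\theta$ and the function $h$ are regular on $X$, and $h(o)\neq0$. There are holomorphic coordinates $y_1,\dots,y_n$ centered at $o$ in which $\xi=\sum w_iy_i\,\partial/\partial y_i$, with positive rational $w_i$.
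\end{lem}

\begin{proof}
Near a general point of a component of $E$, take coordinates $x_1,\dots,x_n$ with $f=x_1^a$ and write $\theta=\sum\theta_j\,\partial/\partial x_j$. Some component of $D_0$ dominates this component of $E$. At its general point, $Y$ has coordinates $z,x_2,\dots,x_n$ with $x_1=z^r$. Up to a unit,
\[
\sigma=z^{-rac}\sum_j\pm\,\theta_j\,dx_1\wedge\dots\wedge\widehat{dx_j}\wedge\dots\wedge dx_n .
\]
As $\sigma$ is holomorphic, the orders along $x_1=0$ satisfy $\ord\theta_1\ge ac>0$, and $\ord\theta_j>ac-1>-1$ for $j>1$. So $\theta$ and $h=a\theta_1/x_1$ have no polar divisors and are regular on $X$. Since $\pi(W)=\{o\}$ and $\ord_Wh=0$, we have $h(o)\ne0$. In particular $\xi$ is holomorphic near $o$.

Near a general point of $W$ write $f=z^N$, where $z$ is a local equation of $W$. Since $\sigma|_W\ne0$, the kernel of $\sigma$ is a line field transversal to $W$ there. Complete $z$ to a coordinate system $(z,u_1,\dots,u_d)$ by first integrals of this line field. From $\iota_\xi\sigma=0$ and $\xi(f)=f$ we get
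\[
\xi=\frac zN\,\frac{\partial}{\partial z}.
\]
Thus $\xi(\psi)\circ\pi$ vanishes on $W$ for every holomorphic germ $\psi$ at $o$, so $\xi(o)=0$. Each $\Phi_\tau$ is therefore defined near $o$. The formula also shows that $\Phi_{2\pi iN}$ is the identity on open sets arbitrarily close to $o$, hence near $o$. So the flow in imaginary time is a circle action on the germ $(X,o)$. By Cartan's linearization theorem, $\xi=\sum w_iy_i\,\partial/\partial y_i$ in suitable coordinates, with $Nw_i\in\Z$. Finally, $y_i\circ\pi$ equals $z^{Nw_i}$ times a nonzero function of $u$, and it vanishes on $W$. Hence $w_i>0$.
\end{proof}

We can now finish the proof of the theorem. Let $U^*=U\m\{h=0\}$. By \eqref{xi}, the local flow on $U^*$ preserves the measure $\mu=|h|^2|f|^{-2c}|\omega|^2$. Blow up $Y$, away from the cover of $U^*$, until the complement of this cover has simple normal crossings. The pull-back of $\sigma$ to an exceptional divisor is zero, since the image of this divisor has dimension less than $d$. Its pull-back to the components of $D'$ and of $\{h=0\}$ is zero by Lemma \ref{sigma}. So Lemma \ref{complete} below applies: \emph{the trajectory of $\xi$ through almost every point of $U^*$ is defined for all $\tau\in\C$.}

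Let $\varphi$ be the inverse of the chart of Lemma \ref{lin}, defined on a small polydisc on which $h\circ\varphi$ has no zeros. We claim that $\varphi$ is polynomial. Let $x$ be a regular function on $X$, and write $x\circ\varphi=\sum_{j\ge0}Q_j(y)$, where $Q_j$ is the sum of the monomials of weight $j/N$. Fix a closed ball $B$ in the polydisc on which $f\circ\varphi$ has no zeros. For $y\in B$ and $\lambda=e^{\tau/N}$ with $|\lambda|\le 1$ we have
\[
x\big(\Phi_\tau(\varphi(y))\big)=\sum_jQ_j(y)\lambda^j=:q_y(\lambda).
\]
For almost every $y$ the left side is an entire periodic function of $\tau$, so $q_y$ is entire.

Choose $\delta>0$ so small that $|x\circ\pi|^\delta$ is integrable on $Y$ for a smooth volume form. If $|\lambda|\ge1$, then $\Phi_\tau$ sends almost all of $\varphi(B)$, injectively and preserving $\mu$, into the set $\{C_1\le|f|\le C_2|\lambda|^N\}$. Here and below the $C_i$ are positive constants independent of $\lambda$ and $r$. The form $s^{-1}\Theta=m\,s^{-2}ds\wedge\sigma$ is holomorphic on $Y\m D_0$. Therefore
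\[
\int_B|q_y(\lambda)|^\delta\,d(\varphi^*\mu)\le\int_{C_1\le|f|\le C_2|\lambda|^N}|x|^\delta\,d\mu\le C_3|\lambda|^{2N/m}.
\]
By Cauchy's inequality and the subharmonicity of $|q_y|^\delta$, for $r\ge2$ we have
\[
r^{j\delta}|Q_j(y)|^\delta\le\max_{|\lambda|=r}|q_y(\lambda)|^\delta\le\frac4{\pi r^2}\int_{r/2\le|\lambda|\le3r/2}|q_y(\lambda)|^\delta\,dA(\lambda),
\]
where $dA$ is the area element. Integration over $B$ gives $r^{j\delta}\int_B|Q_j|^\delta\,d(\varphi^*\mu)\le C_4r^{2N/m}$. Letting $r\to\infty$, we see that $Q_j=0$ when $j\delta>2N/m$. So $\varphi$ extends to a morphism $\C^n\to X$, as claimed.

Since $\xi(f)=f$, the polynomial $f\circ\varphi$ is weighted homogeneous with weights $w_i$. Write $\varphi^*(h\omega)=v(y)\,dy_1\wedge\dots\wedge dy_n$. By \eqref{xi} we have $L_\xi(h\omega)=c\,h\omega$, that is, $\xi(v)=(c-\sum w_i)v$. As $v(0)\ne0$, it follows that $\sum w_i=c$ and that $v$ is constant. Hence $\varphi$ is \'etale and its image avoids $\{h=0\}$.

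For every $y\in\C^n$, the curve $\tau\mapsto\varphi(e^{w_1\tau}y_1,\dots,e^{w_n\tau}y_n)$ is thus a trajectory of the field $\xi$, which is holomorphic on $X\m\{h=0\}$. If $\varphi(y)=\varphi(y')$, the two trajectories coincide. For $\operatorname{Re}\tau\ll0$ both arguments lie in the polydisc, where $\varphi$ is injective, so $y=y'$. Thus $\varphi$ is an open embedding. The complement of its image is a divisor, because this image is affine. As $\Pic X=0$, this divisor has a global equation. The equation is a unit on $\C^n$, hence constant. So $\varphi$ is an isomorphism, and (d) is proved. \qed

\begin{lem}\label{complete}
Let $Y$ be a compact complex manifold of dimension $n$, $T\subset Y$ a simple normal crossing divisor, and $s:Y\to\PP^1$ a holomorphic map with $s^{-1}(\{0,\infty\})\subset T$. Let $\sigma$ be a closed holomorphic $(n-1)$-form on $Y$ such that $\sigma|_Z=0$ for every component $Z$ of $T$ not contained in $s^{-1}(\{0,\infty\})$. Suppose that $\Theta=m\frac{ds}s\wedge\sigma$, where $m>0$, has no zeros on $Y\m T$, and define $\xi$ by $\iota_\xi\Theta=\sigma$. Then the trajectory of $\xi$ through almost every point of $Y\m T$ exists in $Y\m T$ for all complex times.
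\end{lem}

\begin{proof}
The local flow $\Phi_\tau$ preserves $\mu=|\Theta|^2$ and satisfies $s\circ\Phi_\tau=e^{\tau/m}s$. Let $R(p)\in(0,\infty]$ be the radius of the largest disc centered at $0$ on which the trajectory of $p$ exists in $Y\m T$. The function $R$ is lower semicontinuous. We first show that
\begin{equation}\label{L2}
\int_{a\le|s|\le b}R^{-2}\,d\mu<\infty\qquad\text{for } 0<a<b<\infty .
\end{equation}

Let $p_0\in Y$ with $s(p_0)\in\C^*$. Take coordinates at $p_0$ with $T=\{z_1\cdots z_l=0\}$, $l\ge0$, and put $dz=dz_1\wedge\dots\wedge dz_n$. The form $\Theta$ is holomorphic near $p_0$ and has no zeros off $T$. So $\Theta=v\,dz$, where $v$ is a unit times a monomial in $z_1,\dots,z_l$. Write $\sigma=\iota_\eta dz$ with a holomorphic vector field $\eta$, so that $\xi=\eta/v$. The hypothesis on $\sigma$ means that $z_j$ divides $\eta(z_j)$ for $j\le l$.

Pass to the coordinates $\log z_1,\dots,\log z_l,z_{l+1},\dots,z_n$. In them $\eta$ has bounded coefficients. Moreover, $|v|$ varies by a bounded factor on a polydisc of fixed radius around any point $p\notin T$ close to $p_0$. Cauchy's existence theorem gives $R(p)\ge C|v(p)|$ with a constant $C>0$. Hence $R^{-2}\mu\le C^{-2}|dz|^2$ near $p_0$, and \eqref{L2} follows by compactness.

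Fix $r>0$ and put
\[
I(p)=\int_{|\tau|<\min(R(p),r)}R(\Phi_\tau(p))^{-2}\,dA(\tau).
\]
For each $\tau$, the map $\Phi_\tau$ is injective and preserves $\mu$ on the open set $\{R>|\tau|\}$. By Fubini's theorem and \eqref{L2},
\[
\int_{a\le|s|\le b}I\,d\mu\le\pi r^2\int_{ae^{-r/m}\le|s|\le be^{r/m}}R^{-2}\,d\mu<\infty .
\]
So $I$ is finite almost everywhere.

Suppose that $R(p)<r$. Then there is a point $\tau_0$ with $|\tau_0|=R(p)$ across which the trajectory of $p$ does not continue. For $|\tau|<R(p)$ we have $R(\Phi_\tau(p))\le|\tau-\tau_0|$, and so
\[
I(p)\ge\int_{|\tau|<|\tau_0|}|\tau-\tau_0|^{-2}\,dA(\tau)=\infty .
\]
Therefore $R\ge r$ almost everywhere. Since $r$ is arbitrary, the lemma follows.
\end{proof}

\section{Proof of Corollary \ref{emb}}

Let $E=\{g=0\}$ and $c=\sum w_i<1$. Cutting a neighbourhood of the origin into shells which are homothetic under the weighted action, we see that $c_0(g)=c$. Let $\psi:E\to\C^n$ be a closed embedding and let $f$ be a reduced equation of its image. The hypersurface germs $(E,0)$ and $(\psi(E),\psi(0))$ are isomorphic, so their equations differ by a local biholomorphism and a unit. Hence $\psi(0)$ is an isolated critical point of $f$ with threshold $c$. As $E$ is contractible, Theorem \ref{main} applies. After composing $\psi$ with an automorphism, we may assume that $\psi(0)=0$ and that $f$ is weighted homogeneous, again with weights of sum $c$.

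We show that $\psi^*:\C[y]/(f)\to\C[x]/(g)$ respects the gradings. The residue $\omega_E$ of $dx_1\wedge\dots\wedge dx_n/g$ generates the dualizing sheaf of $E$. All units on $E$ are constant, so the measure $\nu=|\omega_E|^2$ on $E\m\{0\}$ is intrinsic up to a constant factor. The weighted homothety of ratio $r>0$ multiplies $\nu$ by $r^{-2(1-c)}$.

Let $p\ne0$ be a regular function on $E$, and let $w_-(p)$ and $w_+(p)$ be the lowest and highest weights of its homogeneous components. The integral of $|p|^\delta\nu$ over the shell of size $r$ is comparable to $r^{\delta w_-(p)-2(1-c)}$ as $r\to0$, and to $r^{\delta w_+(p)-2(1-c)}$ as $r\to\infty$. So, for $\delta>0$, the measure $|p|^\delta\nu$ is finite near $0$ if and only if $\delta w_-(p)>2(1-c)$. It is finite near infinity if and only if $\delta w_+(p)<2(1-c)$. The same holds on $\psi(E)$. Thus $\psi^*$ preserves $w_-$ and $w_+$, and therefore it is graded.

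Lift each $\psi^*(y_i)$ to a polynomial which is homogeneous of the same weight. We get a graded homomorphism $\C[y]\to\C[x]$. It is bijective on the cotangent spaces at the origin, because $f$ and $g$ have no linear terms. By the graded Nakayama lemma it is onto, hence an isomorphism. This is the required extension of $\psi$. \qed

\section{Proof of Proposition \ref{ex}}

The polynomial \eqref{tdp} is $P=3x-2y+zQ$, where $Q=3x^2-y^2+x^3z$. The surface $S=\{P=1\}$ is smooth and contractible, and its logarithmic Kodaira dimension is one \cite{tDP}. Along the line $L=S\cap\{z=0\}$, the functions $x,z$ are local coordinates on $S$. Substituting $y=(3x-1-x^2-zu)/2$ in $P-1$, we obtain the polynomial
\[
f(x,z,u)=x^2+z(u+Q).
\]
The function $v=-u-Q$ identifies $E=f^{-1}(0)\subset\C^3$ with the surface $\{zv=x^2\}\subset S\times\C$. So $E$ is the union of $S\m L$ and of the line $L'=\{x=z=0\}$. It is irreducible, and its only singular point is the node $x=z=v=0$.

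Let $\bar E$ be the closure of $E$ in $S\times\PP^1$. The map $\bar E\to S$ contracts one curve $C\cong\PP^1$ and is an isomorphism elsewhere. Hence $\bar E$ is simply connected and has the homology of $C$. The curve $\bar E\m E\cong\C$ lies in the smooth part of $\bar E$ and meets $C$ transversally at one point. By the Gysin sequence, $E$ has the integral homology of a point. The group $\pi_1(E)$ is normally generated by a meridian of $\bar E\m E$, which can be chosen in $C\cap E=L'\cong\C$. So $E$ is contractible.

Suppose that $\rho_\lambda$, $\lambda\in\C^*$, is an action on $E$. The line $L'$ is invariant, since otherwise its translates would give a dominant morphism $\C^*\times\C\to S$, which the Kodaira dimension of $S$ forbids. The functions $\alpha=1+xz$ and $\beta=1+yz$ satisfy $\alpha^3-\beta^2=z$, and they identify $E\m L'$ with $\C^2\m\{\alpha^3=\beta^2\}$. The units on this surface are the constant multiples of powers of $z$, so $z\circ\rho_\lambda=\lambda^az$ for some integer $a$. The fibers of $z$ on $E\m L'$ are punctured elliptic curves, which have finite automorphism groups. It follows that
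\[
\rho_{\lambda^6}(\alpha,\beta)=(\lambda^{2a}\alpha,\lambda^{3a}\beta).
\]
But $\alpha=1$ on the invariant line $L'$. Hence $a=0$ and the action is trivial. \qed

\smallskip

In particular, $f$ is not quasihomogeneous in any polynomial coordinates, even if weights of arbitrary signs are allowed. Indeed, a nontrivial linear $\C^*$-action on $\C^3$ cannot fix a singular surface pointwise.

\begin{thebibliography}{tDP}

\bibitem[AM]{AM} S.S. Abhyankar, T.T. Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. 276 (1975).

\bibitem[Ai]{Ai} M. Aizenman, \emph{A sufficient condition for the avoidance of sets by measure preserving flows in $\mathbb R^n$}, Duke Math. J. 45 (1978).

\bibitem[AS]{AS} A. Assi, A. Sathaye, \emph{On quasihomogeneous curves}, arXiv:math/0507136.

\bibitem[Bo]{Bo} A. Bodin, \emph{Classification of polynomials from $\C^2$ to $\C$ with one critical value}, Math. Z. 242 (2002).

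\bibitem[Br]{Br} S.A. Broughton, \emph{Milnor numbers and the topology of polynomial hypersurfaces}, Invent. Math. 92 (1988).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).

\bibitem[Gw]{Gw} J. Gwo\'zdziewicz, \emph{Ephraim's pencils}, Int. Math. Res. Not. (2013).

\bibitem[Je]{Je} Z. Jelonek, \emph{A hypersurface which has the Abhyankar--Moh property}, Math. Ann. 308 (1997).

\bibitem[JT]{JT} Z. Jelonek, M. Tib\u ar, \emph{Bifurcation locus and branches at infinity of a polynomial $f:\C^2\to\C$}, Math. Ann. 361 (2015).

\bibitem[Ka]{Ka} S. Kaliman, \emph{Polynomials with general $\C^2$-fibers are variables}, Pacific J. Math. 203 (2002).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1, Amer. Math. Soc., 1997.

\bibitem[LZ]{LZ} V. Lin, M. Zaidenberg, \emph{An irreducible simply connected algebraic curve in $\C^2$ is equivalent to a quasihomogeneous curve}, Soviet Math. Dokl. 28 (1983).

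\bibitem[Mi]{Mi} J. Milnor, \emph{Infinite cyclic coverings}, in: Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem[OA]{OA} OpenAI, \emph{An explicit noncoordinate polynomial with affine three-space zero fibre}, preprint, September 2026, github.com/openai/math.

\bibitem[PS]{PS} C. Peters, J. Steenbrink, \emph{Mixed Hodge Structures}, Springer, 2008.

\bibitem[Sa]{Sa} K. Saito, \emph{Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen}, Invent. Math. 14 (1971).

\bibitem[Su]{Su} M. Suzuki, \emph{Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\C^2$}, J. Math. Soc. Japan 26 (1974).

\bibitem[Th]{Th} R. Thom, \emph{Ensembles et morphismes stratifi\'es}, Bull. Amer. Math. Soc. 75 (1969).

\bibitem[tDP]{tDP} T. tom Dieck, T. Petrie, \emph{Contractible affine surfaces of Kodaira dimension one}, Japan. J. Math. 16 (1990).

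\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem[Za1]{Za1} M. Zaidenberg, \emph{Isotrivial families of curves on affine surfaces, and the characterization of the affine plane}, Math. USSR-Izv. 30 (1988); additions and corrections, ibid. 38 (1992).

\bibitem[Za2]{Za2} M. Zaidenberg, contribution to: R.V. Gurjar et al., \emph{Open problems on open algebraic varieties}, arXiv:alg-geom/9506006.

\bibitem[Za3]{Za3} M. Zaidenberg, \emph{Selected problems}, arXiv:math/0501457.

\end{thebibliography}

\end{document}
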